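\documentclass[12pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sb}{\mathbb S}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\Cs}{\mathcal C}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Ns}{\mathcal N}
\newcommand{\Ps}{\mathcal P}
\newcommand{\Qs}{\mathcal Q}
\newcommand{\Ws}{\mathcal W}
\newcommand{\Ys}{\mathcal Y}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}

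\title[Reduction theory and smooth Markov partitions]{Reduction theory and smooth Markov partitions for closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much of the Bowen--Series and Adler--Flatto description of the geodesic flow extends to a closed hyperbolic manifold $M$ of dimension $n\ge3$. Reduction theory always extends. For every fundamental polyhedron there is an open set of partitions of the sphere at infinity for which the face pairings define a reduction map whose global attractor is a finite union of products and parametrizes a cross-section for the flow. This is the higher-dimensional form of the Reduction Theory Conjecture that originates with Zagier. The Markov property, in contrast, is rigid. The flow has a Markov partition whose boundary at infinity has Hausdorff dimension $n-2$ if and only if $M$ contains a closed totally geodesic hypersurface. It has a piecewise smooth one if and only if such hypersurfaces cut $M$ into pieces with free fundamental groups. The same criteria hold for sofic boundary maps. We also obtain a formula for the entropy.
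\end{abstract}

\maketitle

\section{Introduction}\label{sec intro}

Bowen and Series \cite{BS79} and Adler and Flatto \cite{AF91} reduced the dynamics of a compact hyperbolic surface to a piecewise M\"obius map of the circle at infinity. The description in \cite{AF91} has two finiteness properties: the natural extension of the map lives on a finite union of rectangles, and the symbolic system is sofic. Katok and Ugarcovici \cite{KU17} showed that the first property survives when the break points range over an open set. Abrams and Katok \cite{AK19} identified these unions of rectangles with cross-sections for the geodesic flow and found further positions of the break points for which the second property holds. All of this rests on a fundamental polygon whose sides lie on closed geodesics. A hyperbolic manifold of higher dimension need not contain any closed totally geodesic hypersurface, and our purpose is to determine what remains of the theory there.

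Let $\D$ be the unit ball in $\R^n$ with the metric $2|dp|/(1-|p|^2)$, let $\Sb=\partial\D$, and put $d=n-1$. Let $M=\G\backslash\D$ be a closed hyperbolic manifold, with geodesic flow $\{\varphi^t\}$ on $SM$. Fix any compact convex fundamental polyhedron $\F$. Its \emph{face pairings} are the elements $T\in\G$ for which $\F\cap T\F$ has dimension $n-1$.

A finite Borel partition $\{A_i\}$ of $\Sb$ and elements $T_i\in\G$ define a \emph{boundary map} $f$ and a \emph{reduction map} $F$ by
\[ f(y)=T_iy,\qquad F(x,y)=(T_ix,T_iy)\qquad\text{for } y\in A_i . \]
Here $x\neq y$, and $(x,y)$ stands for the geodesic from $x$ to $y$. We call $f$ \emph{expanding} if $|(f^k)'|\ge C^{-1}\lambda^{-k}$ everywhere for some $C\ge1$ and $\lambda<1$, where $(f^k)'(y)$ is the derivative of the M\"obius branch used at $y$. We call $f$ \emph{sofic} if the words that occur in its itineraries have finitely many follower sets. A set $\Omega$ has \emph{finite product structure} if it is a finite union of Borel sets $X_k\times Y_k$ with $\overline{X_k}\cap\overline{Y_k}=\emptyset$.

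The Reduction Theory Conjecture was formulated for Fuchsian groups in \cite{KU17}, following ideas of Zagier. It asks for an open set of partitions such that the reduction map given by the side pairings is bijective on a set with finite rectangular structure, which orbits enter in finite time. It is treated for the modular group in \cite{KU10}, for surface groups in \cite{KU17}, and for groups with cusps in \cite{AKU25}; in the last two papers entry is proved for almost every orbit. In dimension three, Abrams \cite{Ab19} introduced the term finite product structure in his study of several continued fraction algorithms over the Gaussian integers. Markov maps with round pieces have been built for Kleinian groups whose polyhedra satisfy the extension (``even corners'') condition \cite{Ro96}; see also \cite{HS26}. We know of no reduction theory for general closed manifolds of dimension $n\ge3$.

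Markov partitions for the flow exist in every dimension by the work of Bowen \cite{B73} and Ratner \cite{R73}, but they come from a limiting process. Bowen \cite{B78} discovered that for hyperbolic automorphisms of the $3$-torus their boundaries cannot be piecewise smooth. The toral automorphisms with smooth Markov partitions were determined by Cawley \cite{Ca91}, and the expanding toral endomorphisms by Hughes and de Jong \cite{HJ26}. We answer the corresponding question for the geodesic flow of $M$.

Our first result, Theorem~\ref{thm reduction}, says that reduction theory meets no obstruction. \emph{For $n\ge3$, the face pairings $T_i$ of any $\F$ can be assigned open sets $U_i$ covering $\Sb$ so that, for every partition with $A_i\subset U_i$, the map $F$ has a global attractor with finite product structure.} On the attractor, $F$ is the first return map to a cross-section, and almost every orbit enters it in finite time. In particular the $A_i$ may be bounded by finitely many round spheres and then perturbed freely. The pieces need not be connected, and $f$ need not be onto.

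Our second result, Theorem~\ref{thm rigidity}, says that the Markov property depends on the geometry of $M$. Each rectangle of a Markov partition consists of the geodesics in a product $X_i\times Y_i$, and we call $\bigcup(\partial X_i\cup\partial Y_i)\subset\Sb$ the \emph{boundary} of the partition. It separates $\Sb$, so its Hausdorff dimension is at least $n-2$. For $n\ge3$:
\begin{itemize}
\item the dimension can always be made arbitrarily close to $n-2$;
\item it can be made equal to $n-2$ if and only if $M$ contains a closed immersed totally geodesic hypersurface;
\item the boundary can be made piecewise $C^1$ if and only if finitely many such hypersurfaces cut $M$ into pieces with free fundamental groups.
\end{itemize}
The same statements hold for the pieces $A_i$ of sofic expanding boundary maps and for the sets $X_k$ of attractors.

Both results come from one class of subsets of $\Sb$, those that show only finitely many pictures when magnified by $\G$. This notion is modeled on Cannon's cone types \cite{C84}, on the codings in \cite{CP93}, and on the finite type condition for self-similar sets \cite{NW01}. Choosing an expanding element on each member of an open cover goes back to Sullivan \cite{S85}, and our cross-sections, which are Markov in one direction only, are reminiscent of Putnam's resolving factors \cite{P05}. The rigidity arguments are in the spirit of Bowen's theorem on quasi-circles \cite{B79} and of Zeghib's work on invariant submanifolds \cite{Z95}. The main new step is to take the common refinement of the translates of one partition over all orbit points in a horoball, and to show that it is locally constant in the horoball.

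Section~\ref{sec finite type} introduces and constructs sets of finite type, and Section~\ref{sec cross} builds cross-sections from them. Section~\ref{sec reduction} turns the cross-sections into reduction algorithms, which Section~\ref{sec face} realizes by face pairings. Section~\ref{sec Markov} relates sets of finite type to Markov partitions and sofic maps, and Section~\ref{sec smooth} relates them to totally geodesic hypersurfaces. Examples are given in Section~\ref{sec examples}, and the entropy is computed in Section~\ref{sec entropy}.

\section{Sets of finite type}\label{sec finite type}

We write $o$ for the origin, $\varrho$ for hyperbolic distance, and $D$ for the hyperbolic diameter of $\F$, so every point of $\D$ is within $D$ of $\G o$. Other distances are Euclidean, and $B(x,r)$ is a closed ball in $\Sb$. Recall that $\G$ acts minimally on $\Sb$ and that its nontrivial elements are loxodromic. For $g\in\G$, $a=g^{-1}o$ and $p,q\in\overline\D$,
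\begin{equation}\label{mobius}
\begin{gathered}
|gp-gq|^2=|g'(p)|\,|g'(q)|\,|p-q|^2,\\
|g'(p)|=\frac{1-|a|^2}{|p-a|^2+(1-|a|^2)(1-|p|^2)} .
\end{gathered}
\end{equation}
Thus a bound for $|g'|$ on a set is a Lipschitz bound for $g$ on that set. Put $\sigma(g)=1-|go|^2=1-|a|^2$. Taking $q=o$ gives
\begin{equation}\label{conv}
|gp-go|\cdot|p-g^{-1}o|\le\sigma(g).
\end{equation}
A \emph{zoom} at $(x,r)$, where $x\in\Sb$ and $0<r\le1$, is an element $g\in\G$ with $\varrho(g^{-1}o,(1-r)x)\le D$. Both $\sigma(g)$ and $|x-g^{-1}o|$ are then comparable to $r$. By \eqref{mobius} there is $\kappa\ge1$ such that every zoom satisfies
\begin{equation}\label{zoom}
|g'|\le\frac\kappa r\ \text{ on }\Sb,\qquad |go-gx|\ge\frac2\kappa,\qquad |(g^{-1})'|\le\kappa r\ \text{ on }B(gx,1/\kappa).
\end{equation}

\begin{lem}\label{distortion}
Given a finite set $\Phi\subset\G$, $C\ge1$ and $\lambda<1$, there is $\rho>0$ with the following property. If $w=h_k\cdots h_1$ with $h_j\in\Phi$, and $z\in\Sb$ satisfies $|(h_j\cdots h_1)'(z)|\le C\lambda^j$ for all $j\le k$, then $|z-w^{-1}o|\ge\rho$.
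\end{lem}

\begin{proof}
By the chain rule, the gradient in $\R^n$ of $\log|w'|$ at $z$ is bounded by a convergent geometric series. By \eqref{mobius} its length is $2|a|/|z-a|$, where $a=w^{-1}o$. Together with $|z-a|\ge1-|a|$, this bounds $|z-a|$ from below.
\end{proof}

\begin{defn}
A Borel set $E\subset\Sb$ is of \emph{finite type} if for every compact $K\subset\Sb$ and every $\e>0$ the family
\[ \{\,gE\cap K : g\in\G,\ \dist(go,K)\ge\e\,\} \]
is finite.
\end{defn}

It suffices to check this for balls $K$. Sets of finite type form a Boolean algebra. This algebra is $\G$-invariant, because $|gho-go|\to0$ as $g\to\infty$ with $h$ fixed. Let $\partial_0E\subset\partial E$ be the closed set of points that have no neighborhood on which $1_E$ is almost everywhere constant. If $E$ is of finite type then so are $\overline E$, $\partial E$ and $\partial_0E$, since the traces of their translates on $K$ are determined by the trace of $gE$ on the $\e/2$-neighborhood of $K$.

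\begin{lem}\label{self-similar}
Let $E_1,\dots,E_m$ be nonempty compact sets. Suppose that each $E_i$ is the union of a set $E_i^0$ of finite type and finitely many sets $hE_j$, where $h\in\G$ and $|h'|\le1/2$ on $E_j$. Then each $E_i$ is of finite type.
\end{lem}

\begin{proof}
Substituting the equations into one another produces terms $wE_j$ and $wE_j^0$, where $w$ is a product of $k$ of the given elements. We have $\sigma(w)\le4\cdot2^{-k}$ by \eqref{mobius}. By Lemma~\ref{distortion} and \eqref{conv}, the set $wE_j$ lies within $\sigma(w)/\rho$ of $wo$.

Let $\dist(go,K)\ge\e$ and $r=\sigma(g)$. Starting from $E_i$, keep substituting into each term $wE_j$ as long as $\sigma(w)>r$. This writes $E_i$ as a finite union of terms of two kinds.

The first kind is $wE_j$ with $\sigma(w)\le r$ and $\sigma(w)/r$ bounded below. By \eqref{conv}, $g^{-1}K$ lies within $r/\e$ of $g^{-1}o$. So if $gwE_j$ meets $K$, then $|wo-g^{-1}o|\le r/\rho+r/\e$. This bounds $\varrho(wo,g^{-1}o)$, and $gw$ lies in a finite set independent of $g$.

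The second kind is $wE_j^0$ with $\sigma(w)>r$, so that $\dist(wo,\Sb)>r/2$. On the $\e/2$-neighborhood of $K$ in $\overline\D$ the map $g^{-1}$ is $(4r/\e^2)$-Lipschitz. Hence $\dist(gwo,K)\ge\min(\e/2,\e^2/8)$, and there are finitely many possibilities for $gwE_j^0\cap K$.

Thus $gE_i\cap K$ is a union of sets from a finite list.
\end{proof}

We write $\Hs^t$ for $t$-dimensional Hausdorff measure. \emph{Fine covers} are finite covers of $\Sb$ by compact sets, with arbitrarily small mesh.

\begin{prop}\label{existence}
For every $t>d-1$ there are fine covers by sets $E$ of finite type with $\Hs^t(\partial E)<\infty$. The same holds for $t=d-1$ if almost every point of $\Sb$ is interior to arbitrarily small round balls of finite type.
\end{prop}

\begin{proof}
Fix $0<\e<1/(3\kappa)$ and finitely many points $z_i$ such that the balls $B(z_i,\e/2)$ cover $\Sb$. Put $B_i=B(z_i,\e)$ and $B_i^+=B(z_i,2\e)$. Given $x\in\Sb$ and a small $r>0$, let $h^{-1}$ be a zoom at $(x,2\kappa r/\e)$, and choose $j$ with $h^{-1}x\in B(z_j,\e/2)$. With $\kappa_1=2\kappa^2/\e$, \eqref{zoom} gives
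\begin{equation}\label{tile}
B(x,r)\subset hB_j\subset hB_j^+\subset B(x,\kappa_1r),\qquad |h'|\le\kappa_1r\ \text{ on }B_j^+ .
\end{equation}
We write $h=h_x$ and $j=j(x)$. Let $S_i$ be a maximal $r$-separated subset of $B_i$. Let $E_i^0\subset B_i^+$ be a finite union of closed round balls of finite type, to be chosen below. If $\kappa_1r\le\e$, the substitution
\[ E_i\ \longmapsto\ E_i^0\cup\bigcup_{x\in S_i}h_xE_{j(x)} \]
preserves the tuples of compact sets with $B_i\subset E_i\subset B_i^+$ and contracts the Hausdorff metric. Its fixed point $(E_i)$ covers $\Sb$, has mesh at most $4\e$, and is of finite type by Lemma~\ref{self-similar}.

Let $S_i'$ consist of those $x\in S_i$ for which $B(x,\kappa_1r)$ is not contained in $\Int B_i\cup\Int E_i^0$. Then
\begin{equation}\label{bdry}
\partial E_i\subset\partial E_i^0\cup\bigcup_{x\in S_i'}h_x\partial E_{j(x)} .
\end{equation}
The balls $B(x,2\kappa_1r)$, $x\in S_i'$, have bounded overlap. Each meets $\partial B_i$ in a set of $\Hs^{d-1}$-measure comparable to $r^{d-1}$. For small $r$ they lie in any prescribed neighborhood of the compact set $\partial B_i\setminus\Int E_i^0$. Therefore
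\[ \limsup_{r\to0}\ r^{d-1}\,\#S_i'\ \le\ \kappa_2\,\Hs^{d-1}(\partial B_i\setminus\Int E_i^0), \]
where $\kappa_2$ depends only on $\e$, $\kappa$ and $d$.

We can now arrange that $\Theta=(\kappa_1r)^t\max_i\#S_i'<1$. If $t>d-1$, take $E_i^0=\emptyset$ and $r$ small. If $t=d-1$, use Fubini's theorem to choose the $z_i$ so that $\Hs^{d-1}$-almost all of $\partial B_i$ is covered by interiors of balls of finite type with diameter less than $\e$. Let $E_i^0$ be a union of enough of these balls, and then take $r$ small.

Finally iterate \eqref{bdry}. The points of $\partial E_i$ that lie in none of the resulting images of the $\partial E_j^0$ are covered, for each $k$, by sets whose diameters have $t$-th powers summing to $O(\Theta^k)$. Hence $\Hs^t(\partial E_i)\le\sum_k\Theta^k\max_j\Hs^t(\partial E_j^0)<\infty$.
\end{proof}

\section{Cross-sections}\label{sec cross}

Let $b(p,y)=\log\frac{1-|p|^2}{|p-y|^2}$. We give a unit vector at $p$, tangent to the geodesic $(x,y)$, the coordinates $(x,y,s)$ with $s=b(p,y)$. Then
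\begin{equation}\label{coordinates}
\varphi^t(x,y,s)=(x,y,s+t),\qquad g(x,y,s)=(gx,\,gy,\,s-\log|g'(y)|).
\end{equation}
Put $\theta=1/(4\cosh D)$. A geodesic $(x,y)$ that passes within $D$ of $o$ has $|x-y|\ge8\theta$.

Fix a finite partition $\Ps$ of $\Sb$ into sets of finite type that have diameter at most $\theta$ and boundary of measure zero. Proposition~\ref{existence} provides one.

\begin{lem}\label{refinement}
There is a finite refinement $\Qs$ of $\Ps$, whose atoms are finite intersections of translates of atoms of $\Ps$, with the following property. If $Q\in\Qs$, $\sigma(g)<\theta^2$ and $\dist(go,Q)\ge4\theta$, then $Q$ lies in one atom of $g\Qs$.
\end{lem}

\begin{proof}
For $P\in\Ps$ let $\G_P=\{h:\dist(ho,P)\ge2\theta\}$. The partitions $h\Ps$, $h\in\G_P$, induce only finitely many partitions of $P$. Define $\Qs$ on $P$ to be their common refinement.

Let $Q\subset P$ and $g$ be as in the statement. Then $\dist(go,P)\ge3\theta$, so $g\in\G_P$, and $g^{-1}Q\subset P'$ for some $P'\in\Ps$. By \eqref{conv}, $g^{-1}Q$ is within $\theta$ of $g^{-1}o$, so $\dist(g^{-1}o,P')<\theta$. If $h\in\G_{P'}$, it follows that $|ho-g^{-1}o|>\theta$, and \eqref{conv} gives $|gho-go|<\theta$. Thus $gh\in\G_P$, and $g^{-1}Q$ lies in one atom of $h\Ps$. As this holds for all $h\in\G_{P'}$, the set $g^{-1}Q$ lies in one atom of $\Qs$.
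\end{proof}

To the horoball $\{b(\cdot,y)\ge s\}$ we attach the infinite partition
\[ \Cs(y,s)=\bigvee_{b(go,y)\ge s}g\Qs \]
of $\Sb$. It becomes coarser as $s$ increases, and $g\Cs(y,s)=\Cs(gy,s-\log|g'(y)|)$.

\begin{lem}\label{locally constant}
Suppose $s_0\ne b(go,y_0)$ for all $g\in\G$, and let $K\subset\Sb\setminus\{y_0\}$ be compact. Then finitely many atoms of $\Cs(y_0,s_0)$ meet $K$. Each of them is a finite intersection of translates of atoms of $\Ps$, has positive distance from $y_0$, and is an atom of $\Cs(y,s)$ for all $(y,s)$ near $(y_0,s_0)$.
\end{lem}

\begin{proof}
For $x\in K$, choose $go$ within $D$ of a point far along the geodesic $(x,y_0)$. Then $b(go,y_0)>s_0$ and $|g^{-1}x-g^{-1}y_0|>6\theta$, and the same $g$ works for nearby $x$. So $K$ is covered by finitely many sets $gQ$ with $Q\in\Qs$, $b(go,y_0)>s_0$ and $\dist(g^{-1}y_0,Q)>5\theta$. It suffices to treat one of them, and by equivariance we may take $g=1$.

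For $(y,s)$ near $(y_0,s_0)$ we have $s_0-1<s<b(o,y)$ and $\dist(y,Q)>5\theta$. In particular $Q$ is a union of atoms of $\Cs(y,s)$. If $b(ho,y)\ge s$, then $|ho-y|^2\le e^{1-s_0}\sigma(h)$. Outside a finite set $\Phi\subset\G$ that does not depend on $(y,s)$, this gives $|ho-y|<\theta$ and $\sigma(h)<\theta^2$, and then $h\Qs$ does not cut $Q$ by Lemma~\ref{refinement}. Hence the atoms inside $Q$ are determined by the finite set $\{h\in\Phi:b(ho,y)\ge s\}$, which is constant near $(y_0,s_0)$.
\end{proof}

\begin{defn}
A \emph{gate} is a set $G=\{(x,y,s(y)):x\in C,\ y\in\overline V\}\subset S\D$, where $V\subset\Sb$ is an open round ball, $\overline C\cap\overline V=\emptyset$, the function $s$ is smooth, and $C$ is an atom of $\Cs(y,s(y))$ for every $y\in\overline V$. A \emph{core} of $G$ is the part of $G$ over a compact set $K\subset V$.
\end{defn}

Translates of gates are gates. If an orbit ending at $y$ crosses a gate $G$ and later a gate $G'$, then $C\subset C'$, because $\Cs(y,s)$ coarsens with $s$. Consequently \emph{the gates and cores that an orbit crosses after $G$, and the crossing times, depend only on $y$}.

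\begin{prop}\label{gates}
There are finitely many gates $G_q$, with data $C_q$ and $V_q$ and with cores over sets $K_q$, and a number $L$, such that
\begin{enumerate}[\rm(a)]
\item the sets $g\overline{G_q}$ are disjoint for distinct pairs $(g,q)$;
\item every orbit segment of length $L$ meets a translate of a core.
\end{enumerate}
Each $C_q$ is a finite intersection of translates of atoms of $\Ps$. The $K_q$ can be taken from any family of sets that provides fine covers.
\end{prop}

\begin{proof}
For $y_0\in\Sb$ choose $s_0$ as in Lemma~\ref{locally constant}. Consider the atoms $C$ of $\Cs(y_0,s_0)$ that meet $\{x:|x-y_0|\ge7\theta\}$. The compact set $\overline C\times\{y_0\}\times\{s_0\}$ is disjoint from its nontrivial translates, since $gy_0=y_0$ and $|g'(y_0)|=1$ force $g=1$. So there are a ball $W=B(y_0,\beta)$, $\beta\le\theta$, and a compact interval $J$ around $s_0$ such that, for each of these $C$, the \emph{box} $\overline C\times W\times J$ lies in $S\D$ and is disjoint from its nontrivial translates, and $C$ is an atom of $\Cs(y,s)$ on $W\times J$. Let $W'=B(y_0,\beta/2)$. By compactness of $\Sb$ we obtain finitely many boxes such that the sets $C\times W'$ cover $\{|x-y|\ge8\theta\}$.

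We treat the boxes one at a time. Only finitely many translates of the closed gates already chosen meet the current box, and the height of each depends only on $y$. So every $y\in W'$ lies in an open ball $V_y\subset W$ for which $\overline C\times\overline{V_y}\times J_y$ misses them, for some open interval $J_y\subset J$. Cover $W'$ by finitely many sets $K$ of the given family, each contained in some $V_y$. Give each $K$ the gate $C\times\overline{V_y}\times\{s\}$, using distinct heights $s\in J_y$. This preserves (a).

Every unit vector has a translate based within $D$ of $o$. That translate has $(x,y)\in C_q\times K_q$ for some $q$, and $|s|\le D$. This gives (b).
\end{proof}

By (a) and compactness, consecutive crossings of the sets $g\overline{G_q}$ are at least some time $\delta>0$ apart. Any $G_q$ may be replaced by a translate.

\section{The reduction procedure}\label{sec reduction}

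Call $y\in\Sb$ \emph{transitive} if the forward orbits ending at $y$ are dense in $SM$. By ergodicity of the flow, almost every $y$ is transitive.

\begin{defn}\label{def reduction}
A boundary map $f$ \emph{has a reduction theory} if it is expanding and there is a set $\Omega$, its \emph{attractor}, with the following properties.
\begin{enumerate}
\item $\Omega$ has finite product structure, and $F:\Omega\to\Omega$ is a bijection.
\item Every orbit of $F$ approaches $\Omega$ exponentially fast. If $y$ is transitive and $x\ne y$, then $F^k(x,y)\in\Omega$ for all large $k$.
\item There is an injective Borel map $\Omega\to SM$ that sends each geodesic to a vector tangent to its projection. Every orbit of the flow meets the image, the return times are bounded above and away from zero, and the first return map is $F$.
\end{enumerate}
\end{defn}

Let $y\in\overline{V_q}$. We call a pair $(g,q')$ \emph{admissible} at $(q,y)$ if $y\in gV_{q'}$ and the orbits leaving $G_q$ toward $y$ later cross $gG_{q'}$, without meeting a translate of a core strictly in between. The next core crossed always provides an admissible pair.

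\begin{lem}\label{open}
The set of $y$ for which a given pair is admissible at $(q,y)$ is open in $\overline{V_q}$.
\end{lem}

\begin{proof}
Let $(g,q')$ be admissible at $(q,y)$, let $y_k\to y$ in $\overline{V_q}$, and fix $x\in C_q$. For large $k$ the orbit $(x,y_k)$ crosses $gG_{q'}$, at nearly the same time as $(x,y)$ does. Suppose that infinitely many of these orbits meet a translated core in between. By local finiteness we may take it to be the same core each time. Cores are closed in the variable $y$, so $(x,y)$ meets it too. By Proposition~\ref{gates}(a) it does so strictly between the two gates, a contradiction.
\end{proof}

\begin{prop}\label{criterion}
Suppose that the balls $\overline{V_q}$ are disjoint, and let $V=\bigcup V_q$. Let $f$ be a boundary map such that, for some $m$,
\begin{enumerate}[\rm(i)]
\item every $y\in\Sb$ has $f^j(y)\in V$ for some $1\le j\le m$;
\item if $y\in V_q$ first returns to $V$ in $V_{q'}$, by the branch $g^{-1}$, then $(g,q')$ is admissible at $(q,y)$.
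\end{enumerate}
Then $f$ has a reduction theory. Its attractor $\bigcup X_k\times Y_k$ has nonempty interior. The $X_k$ are translates of the $C_q$, and the $Y_k$ are finite Boolean combinations of translates of the $A_i$ and the $K_q$.
\end{prop}

\begin{proof}
Put $\Omega_1=\bigcup C_q\times V_q$ and $\Omega_0=\bigcup C_q\times K_q$. The gates define an injection $\iota:\Omega_1\to SM$. By (i) and (ii), a point of $\Omega_1$ returns to $\Omega_1$ within $m$ steps of $F$. The return moves it forward along the flow by time at least $\delta$, without passing over $\iota(\Omega_0)$. By Proposition~\ref{gates}(b) it therefore reaches $\Omega_0$ in a bounded number of steps. Moreover, the first return map of $F$ to $\Omega_0$ is the first return map of the flow to $\iota(\Omega_0)$, so it is a bijection. The return time $r(y)$ is the least $j\ge1$ with $f^j(y)\in\bigcup K_q$. Define
\[ \Omega=\{\,F^j(x,y):(x,y)\in\Omega_0,\ 0\le j<r(y)\,\}. \]
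Each point of $\Omega$ has only one such representation, as one sees by following it to its next visit to $\Omega_0$. Hence $F$ is a bijection of $\Omega$. Sorting the points by $q$, by $j$, and by the first $j$ symbols of $y$ gives the stated product structure. For (3), send $F^j(x,y)$ to $\varphi^{j\eta}\iota(x,y)$, where $\eta=\delta/\max r$.

An orbit of $f$ of length $k$ makes at least $k/m-2$ returns to $V$. By \eqref{coordinates}, $\log|(f^k)'(y)|$ differs by a bounded amount from the flow time of these returns. So $f$ is expanding. If $g$ is the branch of $f^k$ at $y$, then \eqref{mobius} gives
\begin{equation}\label{contraction}
|g'(x)|\le\frac{4}{|x-y|^2\,|g'(y)|}\le\frac{4C\lambda^k}{|x-y|^2}.
\end{equation}

Now let $x\neq y$. After a bounded number of steps we may assume $y\in K_q$ for some $q$. Choose $x'\in C_q$. The orbit of $(x',y)$ lies in $\Omega$, and by \eqref{contraction} the orbit of $(x,y)$ approaches it exponentially. The translates of $\Omega_0$ cover all geodesics, and the $\partial C_q$ are nowhere dense, so by Baire's theorem there is a nonempty open set $O$ with $\overline O\subset\Int\Omega_0$. If $y$ is transitive, the orbit of $(x',y)$ visits $O$ infinitely often. At a late enough visit the orbit of $(x,y)$ is in $\Omega_0$.
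\end{proof}

\begin{cor}\label{one step}
For every $n\ge2$ there are a finite open cover $\{U_i\}$ of $\Sb$ and elements $T_i\in\G$ such that every partition with $A_i\subset U_i$ gives a boundary map with a reduction theory. Each $T_iU_i$ lies in a single $V_q$, we have $\Omega\subset\Omega_1$, and $F$ is the first return map of the flow to $\iota(\Omega)$.
\end{cor}

\begin{proof}
A closed ball other than $\Sb$ can be moved by $\G$ into any nonempty open set, so we may make the $\overline{V_q}$ disjoint. For $y\in\overline{V_q}$, take an admissible pair $(g,q')$ and put $T=g^{-1}$. By Lemma~\ref{open}, $y$ has a neighborhood $U\subset gV_{q'}$ that misses the other closed balls and such that the pair is admissible on $U\cap\overline{V_q}$. For $y\notin\overline V$, minimality gives a neighborhood $U$ that misses $\overline V$ and an element $T$ that maps $U$ into some $V_q$. Take a finite subcover. Proposition~\ref{criterion} applies with $m=1$. In its proof the points $F^j(x,y)$ now all lie on gates, in the order in which the flow meets them.
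\end{proof}

\begin{remark}
Whatever admissible choices are made, an orbit starting in $V$ arrives at the next core after a bounded number of steps. This plays the role that the cycle property has in \cite{KU10,KU17}.
\end{remark}

\section{Reduction by face pairings}\label{sec face}

In this section $n\ge3$, and $T_1,\dots,T_N$ are the face pairings of $\F$. We use the Cayley graph in which $h$ and $h'$ are adjacent when $h\F$ and $h'\F$ share a face. The tiles that meet a compact connected subset of $\D$ span a finite connected subgraph. We want to spell each admissible move as a word in the $T_i$. Since $f$ has no memory, different stages of these words must use disjoint parts of $\Sb$.

By Lemma~\ref{open} there is a finite set of \emph{moves} $e:q\to q'$, each with an element $g_e$ and a nonempty compact set $Z_e\subset\overline{V_q}$ on which $(g_e,q')$ is admissible, such that the sets $Z_e$ of the moves from $q$ cover $\overline{V_q}$. We take each $Z_e$ to be the intersection of $\overline{V_q}$ with a small ball.

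Form a directed graph with two vertices $q^-$ and $q^+$ for each $q$, and put $Z_{q^\pm}=\overline{V_q}$. Each move $q\to q'$ is an edge $q^+\to(q')^-$. There is also one edge $e:q^-\to q^+$, the \emph{trunk}, with $g_e=1$ and $Z_e=\overline{V_q}$. For every edge $e:v\to v'$ we have $Z_e\subset Z_v\cap g_eZ_{v'}$, and $\Sb\setminus Z_e$ is connected.

\begin{lem}\label{routing}
There are finite connected subgraphs $H_v$ of the Cayley graph and, for each edge $e:v\to v'$, a simple path $\pi_e$ from $H_v$ to $g_eH_{v'}$, with the following property. Call $(a,h)$ a \emph{state} if $a=v$ and $h\in H_v$, or if $a=e$ and $h$ is an interior vertex of $\pi_e$. Then the sets $h^{-1}Z_a$ of distinct states are disjoint.
\end{lem}

\begin{proof}
We draw the graph in $\Sb\times\R$ and then place the drawing near infinity in $\D$. Let $\G$ act on $\Sb\times\R$ by $g(x,t)=(gx,t-\log|g'(x)|)$. For large $\tau$, let $p_\tau(x,t)$ be the point of the radius toward $x$ at hyperbolic distance $\tau+t$ from $o$. Since $1-|gp|^2=|g'(p)|(1-|p|^2)$,
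\begin{equation}\label{polar}
p_\tau^{-1}\circ g\circ p_\tau\to g\quad\text{locally uniformly as }\tau\to\infty .
\end{equation}

Choose points $x_v\notin Z_v$ with trivial stabilizers and in distinct orbits. For each edge $e:v\to v'$ choose a smooth embedded arc $c_e\subset\Sb\setminus Z_e$ from $x_v$ to $g_ex_{v'}$. Let $\alpha>0$ be smaller than all the distances $\dist(x_v,Z_v)$ and $\dist(c_e,Z_e)$, and let $t_0=\max_e\bigl|\log|g_e'(x_{v'})|\bigr|$. There is $L_1$ such that, if $|x-y|\ge\alpha$, $|t|\le t_0+2D+1$ and $\tau$ is large, the ray from $p_\tau(x,t)$ to $y$ is within hyperbolic distance $L_1$ of $o$ at time $\tau$. Let $\G_1$ be the finite set of $\g$ with $\varrho(o,\g o)\le2L_1+D$.

\emph{The drawing.} Perturb the arcs slightly, keeping their endpoints, so that the arcs $\g c_e$, $\g\in\G_1$, are in general position. By this we mean that their interiors avoid all their endpoints and all points $\g x_v$, $\g\in\G_1$, that any two of them meet in finitely many points, and that no three interiors have a common point. This is possible because $d\ge2$. Indeed, first push the $c_e$ off the finitely many fixed points of nontrivial elements of $\G_1\G_1$. The $\G_1$-translates of a short subarc are then disjoint, and one perturbs such subarcs one at a time.

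A crossing is a relation $z=\g z'$ between interior points $z\in c_e$ and $z'\in c_{e'}$, with $\g\in\G_1$ and $(\g,e')\ne(1,e)$. The crossings match finitely many points of the disjoint union of the arcs in disjoint pairs. Lift $c_e$ to an arc $\hat c_e\subset\Sb\times[-t_0,t_0]$ from $(x_v,0)$ to $g_e(x_{v'},0)$. For each pair, raise the lift near $z$ by $2D+1$ if necessary, so that the heights of $\hat c_e$ and $\g\hat c_{e'}$ over $z$ differ by more than $D$.

Let $\Lambda_v=B(x_v,\beta)\times[-1,1]$. We take $\beta$ so small that $B(x_v,\beta)$ is farther than $\alpha$ from $Z_v$, that the balls $\g B(x_v,\beta)$, $\g\in\G_1$, are disjoint, and that such a ball meets $c_e$ only if $\g x_v$ is an endpoint of $c_e$.

\emph{The subgraphs.} Let $H_v$ consist of the $h$ for which $h\F$ meets $p_\tau(\Lambda_v)$. By \eqref{polar}, for large $\tau$ the map $p_\tau$ sends two fixed end segments of $\hat c_e$ into $p_\tau(\Lambda_v)$ and $g_ep_\tau(\Lambda_{v'})$. Let $\Lambda_e$ be the remaining compact subarc of $\hat c_e$. Let $\pi_e$ be a shortest path from $H_v$ to $g_eH_{v'}$ through tiles that meet $p_\tau(\hat c_e)$. Its interior vertices lie outside $H_v\cup g_eH_{v'}$, so their tiles meet $p_\tau(\Lambda_e)$.

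\emph{Disjointness.} Suppose that for arbitrarily large $\tau$ there are distinct states $(a,h)$, $(a',h')$ and points $y\in Z_a$, $y'\in Z_{a'}$ with $h^{-1}y=h'^{-1}y'$. Put $\g=hh'^{-1}$, so that $\g y'=y$ and $(\g,a')\ne(1,a)$. There are $\xi\in\Lambda_a$ and $\xi'\in\Lambda_{a'}$ such that $p_\tau(\xi)$ and $\g p_\tau(\xi')$ both lie in $h\F$. The rays from these two points to $y$ stay within $D$ of each other. At time $\tau$ they are within $L_1$ of $o$ and of $\g o$ respectively. Hence $\g\in\G_1$.

Pass to a subsequence on which $a$, $a'$, $\g$ are constant and $\xi$, $\xi'$ converge. By \eqref{polar}, $\Lambda_a$ and $\g\Lambda_{a'}$ contain points over the same point of $\Sb$ whose heights differ by at most $D$. By construction this is impossible when $a$ and $a'$ are both vertices or both edges. So we may assume that $a$ is an edge $e:v\to v'$ and $a'$ is a vertex. Then $\g x_{a'}$ is an endpoint of $c_e$, which means that $(\g,a')$ is $(1,v)$ or $(g_e,v')$. But then $h=\g h'$ lies in $H_v\cup g_eH_{v'}$, a contradiction.
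\end{proof}

\begin{thm}\label{thm reduction}
Let $M=\G\backslash\D$ be a closed hyperbolic manifold of dimension $n\ge3$, and let $T_1,\dots,T_N$ be the face pairings of a compact convex fundamental polyhedron. There is an open cover $U_1,\dots,U_N$ of $\Sb$ such that, for every Borel partition with $A_i\subset U_i$, the boundary map has a reduction theory. In its attractor $\bigcup X_k\times Y_k$, the $X_k$ come from a finite list that does not depend on the partition, and the $Y_k$ are finite Boolean combinations of round balls and translates of the $A_i$.
\end{thm}

\begin{proof}
Take the $K_q$ to be round balls and apply Lemma~\ref{routing}. Its disjointness conclusion implies that each $\pi_e$ has at least one edge. Translating $G_q$ together with $H_{q^\pm}$ and the paths that start there does not change the sets of the states. So we may assume that the path of each trunk ends at $1\in H_{q^+}$. We call the states $(q^+,1)$ \emph{roots}. Their sets are the $\overline{V_q}$, which are therefore disjoint. Put $V=\bigcup V_q$.

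Direct a spanning tree of $H_{q^+}$ away from the root, and a spanning tree of $H_{q^-}$ toward the start of the trunk. With the paths $\pi_e$, these trees form a directed graph on the states in which every cycle contains a root. The walks from one root to the next correspond to the moves $e:q\to q'$. Such a walk runs through $H_{q^+}$, then $\pi_e$, then the $g_e$-translates of $H_{(q')^-}$ and of the trunk. In the Cayley graph it is a path $1=h_0,h_1,\dots,h_l=g_e$, and $h_j^{-1}Z_e$ lies in the set of its $j$-th state.

Let $Z_e(r)$ be the closed $r$-neighborhood of $Z_e$. For a small $\eta>0$, each move $e$, and $0\le j<l$, introduce the rule
\[ \text{on }\ O_{e,j}=h_j^{-1}\Int Z_e((j+1)\eta)\ \text{ one may apply the face pairing }h_{j+1}^{-1}h_j . \]
Choose $\eta$ so that sets $O_{e,j}$ belonging to different states are disjoint, $Z_e(l\eta)\subset g_eV_{q'}$, and $(g_e,q')$ is admissible on $Z_e(l\eta)\cap\overline{V_q}$. Let $Z$ be the union of the compact sets $h_j^{-1}Z_e(j\eta)\subset O_{e,j}$. It contains $\overline V$, and every rule maps its domain into $Z$.

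An orbit in $Z$ that obeys these rules follows a walk in the graph of states, and it is in $V$ exactly at the roots. It therefore reaches $V$ in a bounded number of steps. Suppose it starts at $y\in V_q$ and follows the walk of the move $e$. Its first step along $\pi_e$ can be made only by a rule of $e$, so $y\in Z_e(l\eta)$. The return branch is $g_e^{-1}$, and $(g_e,q')$ is admissible at $(q,y)$.

It remains to give rules outside $Z$. Put $O_0=V$ and $O_{j+1}=O_j\cup\bigcup_iT_i^{-1}O_j$. By minimality $O_m=\Sb$ for some $m$. Starting with $S_m=\Sb$ and going down, choose compact sets $S_j\subset O_j$ with
\[ S_{j+1}\subset\Int S_j\cup\bigcup_iT_i^{-1}\Int S_j . \]
Let the rank of $y$ be the least $j$ with $y\in S_j$. A point $y\notin Z$ has some rank $j+1\ge1$, so $T_iy\in\Int S_j$ for some $i$. On a small neighborhood of $y$ that misses $Z\cup S_0\cup\dots\cup S_j$, this $T_i$ lowers the rank, and we allow it there. Outside $Z$, every allowed step now either lowers the rank or enters $Z$.

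Let $U_i$ be the union of the open sets on which $T_i$ is allowed. If $A_i\subset U_i$ for all $i$, then $f$ satisfies the hypotheses of Proposition~\ref{criterion}, with bounds that do not depend on the partition.
\end{proof}

A Lebesgue number for $\{U_i\}$ gives a partition with $\overline{A_i}\subset U_i$ whose pieces are bounded by finitely many round spheres. The theorem applies to it and to all nearby partitions.

\section{Markov partitions and sofic maps}\label{sec Markov}

We state the definition of a Markov partition \cite{B73} in the coordinates \eqref{coordinates}. A \emph{rectangle} is the graph in $S\D$ of a continuous function $s$ on $X\times Y$, where the \emph{sides} $X$ and $Y$ are nonempty and disjoint, and each is the closure of its interior. Its interior is the part over $\Int X\times\Int Y$. A \emph{Markov partition} is a finite family of rectangles $R_i$ whose $\G$-translates are disjoint, meet every orbit segment of some fixed length, and satisfy the following condition. If an orbit goes from the interior of $R_i$ to the interior of $gR_j$ and meets no translate in between, then $X_i\subset gX_j$ and $gY_j\subset Y_i$. In the partitions we construct, the functions $s$ are smooth.

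A \emph{self-similar family} is a finite family of nonempty compact sets, at least one of which has interior points, that satisfies the hypothesis of Lemma~\ref{self-similar} with all $E_i^0$ empty.

For a boundary map and a word $u=u_1\dots u_k$, let $[u]$ be the set of points whose itinerary begins with $u$. Put $T_u=T_{u_k}\cdots T_{u_1}$ and $I(u)=T_u[u]$. The followers of $u$ are the words $v$ for which $[v]$ meets $I(u)$.

\begin{prop}\label{sofic}
Let $f$ be an expanding boundary map.
\begin{enumerate}
\item If the $A_i$ are of finite type, there are finitely many sets $I(u)$, and $f$ is sofic. If $\Ys$ is the partition generated by the $A_i$ and the $I(u)$, then $f$ maps each atom of $\Ys$ onto a union of atoms.
\item If $f$ is sofic, the closures of the nonempty $I(u)$ form a self-similar family.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The set $I(u)$ is the intersection of the sets $gA_{u_j}$ with $g=T_{u_k}\cdots T_{u_j}$. Lemma~\ref{distortion}, applied to $w=g^{-1}$, shows that $\dist(go,I(u))\ge\rho$ for all these $g$. Cover $\Sb$ by finitely many compact sets $K$ of diameter at most $\rho/2$. If $K$ meets $I(u)$, then $\dist(go,K)\ge\rho/2$, so $I(u)\cap K$ is an intersection of sets from a finite list. Hence there are finitely many $I(u)$, and finitely many follower sets. The image of an atom contained in $A_i$ is a Boolean combination of the sets $T_i(I(u)\cap A_i)=I(ui)$.

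(2) By \eqref{mobius}, the subset of $\Sb$ where $|g'|\ge c$ lies within $2/c$ of $g^{-1}o$. So the cylinders $[v]$ shrink uniformly, and the followers of $u$ determine $\overline{I(u)}$. Thus there are finitely many such closures, and the empty word gives $\Sb$. Finally $I(u)=\bigcup_{|v|=m}T_v^{-1}I(uv)$, and for large $m$ we have $|(T_v^{-1})'|\le1/2$ on $I(uv)$.
\end{proof}

Let $\Ns$ be a $\G$-invariant family of closed null subsets of $\Sb$ that is stable under finite unions and under passage to closed subsets. Call $E$ \emph{$\Ns$-regular} if $\partial E\in\Ns$. Such sets form a $\G$-invariant Boolean algebra that is stable under closure.

\begin{thm}\label{equivalence}
The following are equivalent.
\begin{enumerate}[\rm(a)]
\item There are fine covers by $\Ns$-regular sets of finite type.
\item The geodesic flow has a Markov partition with $\Ns$-regular sides.
\item There is a sofic expanding boundary map with $\Ns$-regular pieces $A_i$.
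\item There are an expanding boundary map and a set $\Omega=\bigcup X_k\times Y_k$ of positive measure with finite product structure, such that $F(\Omega)=\Omega$ up to null sets and the $X_k$ are $\Ns$-regular.
\item There is a self-similar family of $\Ns$-regular sets.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{(a) implies (b), (c) and (d).} Choose $\Ps$, the $K_q$, and the partition in Corollary~\ref{one step} among the $\Ns$-regular sets of finite type. Then (c) and (d) hold by Propositions~\ref{sofic} and~\ref{criterion}.

For (b), subdivide the $A_i$, without changing $f$, so that each $Y_k$ is a union of pieces. Let $\Ys$ be as in Proposition~\ref{sofic}(1). Then $\Omega$ is the disjoint union of sets $X(Y)\times Y$, $Y\in\Ys$, each contained in a single $C_q\times V_q$. If the branch $T$ on $Y$ maps some point into $Y'$, then
\begin{equation}\label{markov}
TX(Y)\subset X(Y'),\qquad TY\supset Y' .
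\end{equation}
Replace $X(Y)$ and $Y$ by the closures of their interiors, and discard empty products. This preserves \eqref{markov}. Lift the products to the closed gates and flow them forward by distinct times in $(0,\delta/2)$. We obtain rectangles with disjoint translates.

The geodesics whose endpoints avoid all translates of the $\partial X(Y)$ and $\partial Y$ are dense. They meet the rectangles in the order prescribed by $F$, with bounded gaps. The rectangles are closed, so all orbits meet them with bounded gaps. A direct passage from one interior to another persists under perturbation, so it is also made by one of these geodesics. Now \eqref{markov} is the Markov condition.

\emph{(b) implies (e).} For a dense set of $(x,y)\in X_i\times Y_i$, the orbit meets translated rectangles only in their interiors. Let $wR_j$ be the $m$-th one that it meets after $R_i$. Then $y\in wY_j\subset Y_i$. Finitely many pairs $(w,j)$ occur for a given $m$, so $Y_i$ is the union of these sets $wY_j$. The geodesic $w^{-1}(x,y)$ passes within bounded distance of $w^{-1}o$ at a time that precedes its crossing of $R_j$ by at least a constant times $m$. Hence $\dist(w^{-1}o,X_j)\to0$ uniformly as $m\to\infty$. By \eqref{mobius}, $|w'|\le1/2$ on $Y_j$ for large $m$.

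\emph{(c) implies (e)} by Proposition~\ref{sofic}(2).

\emph{(d) implies (e).} The fibers $\Omega^y=\{x:(x,y)\in\Omega\}$ take finitely many values, all $\Ns$-regular. For every $m$ and almost every $y$,
\[ \Omega^y=\bigcup_{|u|=m,\ y\in I(u)}T_u\,\Omega^{T_u^{-1}y}\qquad\text{up to a null set.} \]
By \eqref{contraction}, for large $m$ we have $|T_u'|\le1/2$ on the fibers on the right. Consider the non-null values taken on a set of $y$ of positive measure. Since their boundaries are null, the closures of their interiors satisfy these equations exactly. They form a self-similar family.

\emph{(e) implies (a).} The members are of finite type by Lemma~\ref{self-similar}. By minimality, finitely many translates of a member with interior cover $\Sb$. Repeated substitution makes this cover as fine as we like.
\end{proof}

For $n\ge3$, the proof of Theorem~\ref{thm reduction} shows that the maps in (c) and (d) may be required to act by the face pairings of $\F$.

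\section{Manifolds admitting smooth Markov partitions}\label{sec smooth}

Throughout this section $n\ge3$. A \emph{wall} is a hyperplane of $\D$ with locally finite $\G$-orbit, that is, a lift of a closed immersed totally geodesic hypersurface of $M$. Its boundary is a \emph{wall sphere}. A round $(d-1)$-sphere is a wall sphere exactly when, for each $\e>0$, only finitely many of its translates have diameter at least $\e$. A closed subset of $\Sb$ is \emph{piecewise $C^1$} if it lies in a finite union of compact embedded $C^1$ hypersurfaces, possibly with boundary. It is \emph{piecewise spherical} if it lies in a finite union of round $(d-1)$-spheres.

\begin{lem}\label{walls finite type}
If $W$ is a finite union of wall spheres, every component $E$ of $\Sb\setminus W$ is of finite type.
\end{lem}

\begin{proof}
Let $K$ be a ball and $\dist(go,K)\ge\e$. Each of the spheres $\Sigma$ has a point at a definite distance from $g^{-1}o$. By \eqref{conv}, for all but finitely many $g$, the sphere $g\Sigma$ comes within $\e/2$ of $go$. If it also meets $K$, it has diameter at least $\e/2$. So there are finitely many sets $K\setminus gW$. Each has finitely many components, and $gE\cap K$ is a union of some of them.
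\end{proof}

\begin{lem}\label{round face}
Let $E$ be of finite type. Suppose that $E$ agrees almost everywhere with a round ball $B$ on a neighborhood $U$ of a point $x\in\partial B$. Then $\partial B$ is a wall sphere.
\end{lem}

\begin{proof}
Take zooms $g_k$ at $(x,r_k)$ with $r_k\to0$, $g_ko\to z$ and $g_kx\to x'\ne z$. By \eqref{conv}, the sets $g_k(\Sb\setminus U)$ shrink to $z$. So on any compact set avoiding $z$, we have $g_kE=g_kB$ almost everywhere for large $k$. Along a subsequence, $g_kE$ is independent of $k$ near $x'$. A sphere of positive dimension is determined by any open piece of it, so we may assume that $g_kB=B'$ is independent of $k$.

Suppose that infinitely many distinct spheres $h_j\partial B'$ have diameter at least $\e$. We may assume that they converge to a sphere $\Sigma$ and that $h_jz\to z'$. Take a ball $K$ that is centered on $\Sigma$ and does not contain $z'$. For each large $j$ there is $k$ such that $h_jg_ko$ is within $\dist(z',K)/2$ of $z'$, and $h_jB'\cap K=h_jg_kE\cap K$ almost everywhere. There are only finitely many sets on the right. But each $h_j\partial B'$ meets the interior of $K$, so these sets determine the spheres. This is a contradiction.
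\end{proof}

We shall compare zooms with dilations. Use stereographic coordinates in which $x=0$ and $-x=\infty$, and let $\delta_r(u)=u/r$. The hyperbolic translation $\delta_r^{-1}$ takes $o$ to within bounded distance of $(1-r)x$. So for zooms $g_k$ at $(x,r_k)$, $r_k\to0$, the M\"obius maps $g_k\delta_{r_k}^{-1}$ form a bounded sequence. If $E$ is of finite type, then along a subsequence
\begin{equation}\label{blow-up}
g_k\delta_{r_k}^{-1}\to\psi,\quad g_ko\to\psi(\infty),\quad\text{and $g_kE$ is independent of $k$ near $\psi(0)$.}
\end{equation}

\begin{prop}\label{dimension}
If some set $E$ of finite type has $\partial_0E\ne\emptyset$ and $\dim_H\partial E\le d-1$, then a wall exists.
\end{prop}

\begin{proof}
Put $Z=\partial_0E$, and let $N(S,r)$ be the largest cardinality of an $r$-separated subset of $S$. We first show that some point of $Z$ has a neighborhood $U$ with
\begin{equation}\label{content}
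\liminf_{r\to0}r^{d-1}N(Z\cap U,r)<\infty .
\end{equation}

Suppose not, and let $c=2\cdot8^{d-1}$. We claim that for some $\lambda\in(0,1)$,
\begin{equation}\label{many}
N(Z\cap B(x,r),\lambda r)\ge c\lambda^{1-d}\qquad\text{for all }x\in Z,\ 0<r\le1 .
\end{equation}
Otherwise there are counterexamples $(x_k,r_k)$ with $\lambda_k\to0$. Let $g_k$ be zooms at $(x_k,r_k)$. By \eqref{zoom},
\[ N\bigl(g_kZ\cap B(g_kx_k,1/\kappa),\,\kappa\lambda_k\bigr)<c\lambda_k^{1-d}. \]
Along a subsequence $g_kx_k\to x'$, and the closed set $g_kZ\cap B(x',1/(2\kappa))$ is independent of $k$. It contains $x'$. So \eqref{content} holds for a translate of $Z$, and hence for $Z$. This proves the claim.

By \eqref{many}, each ball $B(x,2r)$ centered in $Z$ contains at least $2(8/\lambda)^{d-1}$ balls of radius $2r'$, $r'=\lambda r/8$, whose centers lie in $Z$ and are $8r'$-separated. Iteration gives a Cantor subset of $Z$. By the mass distribution principle its dimension is at least $d-1+\log2/\log(8/\lambda)$. This contradiction proves \eqref{content}.

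We may take $U$ to be an open ball. Cover $Z\cap U$ by at most $N(Z\cap U,r)$ balls of radius $r$, and let $E_r$ be the union of $E$ with these balls. In $U$, the function $1_{E_r}$ is locally almost everywhere constant off the boundary spheres. So along a sequence $r\to0$ given by \eqref{content}, the sets $E_r$ have bounded perimeter in $U$ and converge to $E$ in measure. By lower semicontinuity $E$ has finite perimeter in $U$. This perimeter is nonzero because $U$ meets $Z$.

De Giorgi's theorem \cite[Theorem 3.59]{AFP00} states that at a point of the reduced boundary, which carries the perimeter, the dilates $\delta_rE$ converge locally in measure to a half-space $H$. Apply \eqref{blow-up} at such a point. The sets $g_kE$ converge in measure near $\psi(0)$ to the round ball $\psi(H)$, and there they do not depend on $k$. So they agree with it almost everywhere near $\psi(0)$, and Lemma~\ref{round face} applies.
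\end{proof}

\begin{prop}\label{smooth}
If $E$ is of finite type and $\partial E$ is piecewise $C^1$, then $\partial_0E$ lies in a finite union of wall spheres.
\end{prop}

\begin{proof}
Apply \eqref{blow-up} at a point $x\in\partial E$. The sets $\delta_r\partial E$ accumulate in $\R^d$ only on finitely many tangent hyperplanes. Near $\psi(0)$ the set $g_k\partial E$ is independent of $k$, so there it lies in the $\psi$-images of these hyperplanes. Since $g_kx\to\psi(0)$, the set $\partial E$ is piecewise spherical near $x$. By compactness it is piecewise spherical.

Take a minimal finite family of round spheres covering $\partial_0E$. Each member $\Sigma$ contains a point of $\partial_0E$ that lies on no other member. Near that point $1_E$ is almost everywhere constant on each side of $\Sigma$, and the two constants differ. So $\Sigma$ is a wall sphere by Lemma~\ref{round face}.
\end{proof}

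\begin{lem}\label{free}
Let $\Ws$ be a union of finitely many orbits of walls, and let $\Sigma_\Ws$ be its image in $M$. The following are equivalent.
\begin{enumerate}[\rm(i)]
\item For each $\e>0$, the spheres of finitely many walls of $\Ws$ cut $\Sb$ into components of diameter less than $\e$.
\item Every component of $M\setminus\Sigma_\Ws$ has free, possibly trivial, fundamental group.
\end{enumerate}
\end{lem}

\begin{proof}
The components $P$ of $\D\setminus\bigcup\Ws$, or \emph{chambers}, are convex and form a locally finite family. So the stabilizer of $P$ acts cocompactly on the closure of $P$ in $\D$. It is a torsion-free hyperbolic group whose boundary is the set $\Lambda(P)$ of limit points of $P$ in $\Sb$. These stabilizers are the groups in (ii). A hyperbolic group has totally disconnected boundary exactly when it is virtually free \cite[Chapter 7]{GH90}, and a torsion-free virtually free group is free. Thus (ii) says that every $\Lambda(P)$ is totally disconnected.

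Assume (i), and take a finite family for a given $\e$. Let $O\subset\Sb$ be the intersection of the open balls that its spheres bound on the side of $P$. Let $x\in\Lambda(P)$. The walls of the family whose spheres contain $x$ have a common point in $\D$. Indeed, along a ray toward $x$ the distance to each of them tends to zero. Translate a sequence of points of the ray into $\F$. By local finiteness, along a subsequence the translated walls are constant, and they all contain the limit point.

In the upper half-space model with $x=\infty$, these walls therefore share a vertical line. The other walls of the family are hemispheres with $P$ on the outside. So near $\infty$ the set $O$ is a nonempty open convex cone in $\R^d$. As $d\ge2$, the point $x$ lies in $\overline O$ and has a neighborhood whose intersection with $O$ is connected. The component of $O$ selected in this way is a locally constant function of $x\in\Lambda(P)$. Hence every connected subset of $\Lambda(P)$ has diameter at most $\e$, and (ii) follows.

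Suppose that (i) fails for $\e$. Enumerate $\Ws$, and choose a component $O_k$ of the complement of the first $k$ spheres with diameter at least $\e$. Along a subsequence, $\overline{O_k}$ converges to a continuum $K$ of diameter at least $\e$, and $O_k$ is eventually on one side of each wall. This selects an open half-space for each wall, and any finitely many of them intersect. A point $p$ on a geodesic with both ends in $K$ lies in all their closures. Only finitely many walls come near $p$, so by convexity a point near $p$ lies in all the open half-spaces. Their intersection is then a chamber $P$ with $K\subset\Lambda(P)$, and (ii) fails.
\end{proof}

\begin{thm}\label{thm rigidity}
Let $M$ be a closed hyperbolic manifold of dimension $n\ge3$.
\begin{enumerate}
\item For every $t>n-2$, the geodesic flow has a Markov partition whose boundary has Hausdorff dimension at most $t$.
\item It has one whose boundary has Hausdorff dimension at most $n-2$ if and only if $M$ contains a closed immersed totally geodesic hypersurface. In that case the boundary can be chosen with finite $\Hs^{n-2}$-measure.
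\item It has one with piecewise $C^1$ boundary if and only if $M$ contains finitely many closed immersed totally geodesic hypersurfaces whose complementary components all have free fundamental groups. In that case the boundary can be chosen piecewise spherical.
\end{enumerate}
The same three statements hold for the sets $\bigcup\partial A_i$ of sofic expanding boundary maps, and for the sets $\bigcup\partial X_k$ of attractors of boundary maps with a reduction theory.
\end{thm}

\begin{proof}
Each regularity condition defines a family $\Ns$, where in (1) we may assume $t<d$. By Theorem~\ref{equivalence} it suffices to decide when its condition (a) holds. For attractors, note that the map constructed from (a) has a reduction theory, and that every attractor has positive measure by Definition~\ref{def reduction}(2). Statement (1) is now Proposition~\ref{existence}.

(2) A fine cover has a member that is neither null nor of full measure, and for it $\partial_0E\ne\emptyset$. So necessity follows from Proposition~\ref{dimension}. Conversely, suppose a wall exists. The ray from $o$ to a transitive point $y$ crosses infinitely many of its translates. Hence $y$ is interior to arbitrarily small balls bounded by wall spheres. These are of finite type by Lemma~\ref{walls finite type}, and Proposition~\ref{existence} applies with $t=d-1$.

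(3) If the hypersurfaces exist, Lemmas~\ref{free} and~\ref{walls finite type} give fine covers by sets of finite type with piecewise spherical boundaries. Conversely, suppose Theorem~\ref{equivalence}(e) gives a self-similar family $\{E_j\}$ with piecewise $C^1$ boundaries. By Proposition~\ref{smooth}, the sets $\partial_0E_j$ lie in the spheres of finitely many walls. Let $\Ws$ be the union of their orbits. Given $\e$, cover $\Sb$ by finitely many sets $gE_j$ of diameter less than $\e$. Take finitely many spheres of $\Ws$ that cover the corresponding sets $g\partial_0E_j$. A component of their complement meets some $gE_j$ in positive measure and misses $g\partial_0E_j$. It is therefore contained in the closed set $gE_j$. So condition (i) of Lemma~\ref{free} holds.
\end{proof}

\section{Examples}\label{sec examples}

\subsection*{Example 1: the extension condition}
Suppose that the hyperplanes through the faces of $\F$ miss the interiors of all tiles. Then they are walls, and the chambers are the open tiles. The same happens for the mirrors if $\G$ has finite index in a cocompact reflection group. These manifolds have piecewise spherical Markov partitions. Theorem~\ref{thm rigidity}(3) shows how far the extension condition can be weakened.

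\subsection*{Example 2: arithmetic manifolds}
If $M$ is arithmetic and has one wall, then walls are dense among all hyperplanes, because the commensurator of $\G$ is dense in the identity component of the isometry group. By compactness of $SM$, finitely many orbits of walls suffice to cross every geodesic segment of length one. The chambers are then bounded, with trivial stabilizers. So an arithmetic manifold either has a piecewise spherical Markov partition, or all its Markov partitions have boundary of dimension greater than $n-2$. The first case includes all closed arithmetic manifolds defined by quadratic forms.

\subsection*{Example 3: the Weeks manifold}
This $3$-manifold contains no immersed totally geodesic surface \cite[Section 5.3]{MR03}. So no expanding boundary map whose pieces have rectifiable boundaries is sofic. Nevertheless, Theorem~\ref{thm reduction} gives maps with a reduction theory for which the $A_i$ and $Y_k$ are bounded by circular arcs. For each of them some $\partial X_k$ has Hausdorff dimension greater than one.

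\section{Application to invariant measures and entropy}\label{sec entropy}

We close with the analogue of the entropy formula of \cite[Section 10]{AK19}, obtained by the same method. By \eqref{mobius}, the measure $d\nu=|x-y|^{-2d}\,dx\,dy$ is M\"obius invariant.

\begin{prop}
Let $f$ have a reduction theory with attractor $\Omega$. Then $f$ preserves the ergodic probability measure $\mu$ with density
\[ \frac{d\mu}{dy}=\frac1{\nu(\Omega)}\int_{\Omega^y}\frac{dx}{|x-y|^{2d}}, \]
the map $F|_\Omega$ is its natural extension, and
\[ h_\mu(f)=\frac{(n-1)\operatorname{vol}(\Sb)\operatorname{vol}(M)}{2^{\,n-1}\,\nu(\Omega)} . \]
\end{prop}

\begin{proof}
Liouville measure equals $2^d\,d\nu\,ds$. Indeed, both measures are M\"obius invariant, so it suffices to compare them at $o$. There $|x-y|=2$, and moving $x$ by a small angle $\beta$ displaces the geodesic by hyperbolic distance $\beta/2$ to first order.

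By Definition~\ref{def reduction}(3), the flow is a special flow over $F|_\Omega$. So $F$ is ergodic for $\nu/\nu(\Omega)$, and the mean return time is $\operatorname{vol}(\Sb)\operatorname{vol}(M)/(2^d\nu(\Omega))$. The flow has entropy $d$, and Abramov's formula gives the stated value for $F$. By \eqref{contraction}, a point of $\Omega$ is determined by the $y$-coordinates of its backward orbit. Hence $F|_\Omega$ is the natural extension of $(f,\mu)$, and the two entropies agree.
\end{proof}

For a surface of genus $g$ this is $\pi^2(4g-4)/\nu(\Omega)$, which is the formula of \cite{AK19} with the constant as corrected in \cite{AKU22}.

\begin{thebibliography}{AKU25}

\bibitem[Ab19]{Ab19} A. Abrams, \emph{Finite partitions for several complex continued fraction algorithms}, arXiv:1911.01999.

\bibitem[AK19]{AK19} A. Abrams and S. Katok, \emph{Adler and Flatto revisited: cross-sections for geodesic flow on compact surfaces of constant negative curvature}, Studia Math. 246 (2019), 167--202.

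\bibitem[AKU22]{AKU22} A. Abrams, S. Katok and I. Ugarcovici, \emph{Flexibility of measure-theoretic entropy of boundary maps associated to Fuchsian groups}, Ergodic Theory Dynam. Systems 42 (2022), 389--401.

\bibitem[AKU25]{AKU25} A. Abrams, S. Katok and I. Ugarcovici, \emph{Reduction theory for Fuchsian groups with cusps}, arXiv:2507.16958.

\bibitem[AF91]{AF91} R. Adler and L. Flatto, \emph{Geodesic flows, interval maps, and symbolic dynamics}, Bull. Amer. Math. Soc. 25 (1991), 229--334.

\bibitem[AFP00]{AFP00} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford Univ. Press, 2000.

\bibitem[B73]{B73} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. 95 (1973), 429--460.

\bibitem[B78]{B78} R. Bowen, \emph{Markov partitions are not smooth}, Proc. Amer. Math. Soc. 71 (1978), 130--132.

\bibitem[B79]{B79} R. Bowen, \emph{Hausdorff dimension of quasi-circles}, Publ. Math. IH\'ES 50 (1979), 11--25.

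\bibitem[BS79]{BS79} R. Bowen and C. Series, \emph{Markov maps associated with Fuchsian groups}, Publ. Math. IH\'ES 50 (1979), 153--170.

\bibitem[C84]{C84} J. Cannon, \emph{The combinatorial structure of cocompact discrete hyperbolic groups}, Geom. Dedicata 16 (1984), 123--148.

\bibitem[Ca91]{Ca91} E. Cawley, \emph{Smooth Markov partitions and toral automorphisms}, Ergodic Theory Dynam. Systems 11 (1991), 633--651.

\bibitem[CP93]{CP93} M. Coornaert and A. Papadopoulos, \emph{Symbolic dynamics and hyperbolic groups}, Lecture Notes in Math. 1539, Springer, 1993.

\bibitem[GH90]{GH90} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Progr. Math. 83, Birkh\"auser, 1990.

\bibitem[HJ26]{HJ26} C. Hughes and H. de Jong, \emph{Smoothness of Markov partitions for expanding toral endomorphisms}, arXiv:2604.00257.

\bibitem[HS26]{HS26} S. Huo and W. Shao, \emph{Markov maps and quasi-conformal deformations associated to geometrically finite Kleinian groups}, arXiv:2610.19533.

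\bibitem[KU10]{KU10} S. Katok and I. Ugarcovici, \emph{Structure of attractors for $(a,b)$-continued fraction transformations}, J. Mod. Dyn. 4 (2010), 637--691.

\bibitem[KU17]{KU17} S. Katok and I. Ugarcovici, \emph{Structure of attractors for boundary maps associated to Fuchsian groups}, Geom. Dedicata 191 (2017), 171--198.

\bibitem[MR03]{MR03} C. Maclachlan and A. Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Grad. Texts in Math. 219, Springer, 2003.

\bibitem[NW01]{NW01} S.-M. Ngai and Y. Wang, \emph{Hausdorff dimension of self-similar sets with overlaps}, J. London Math. Soc. 63 (2001), 655--672.

\bibitem[P05]{P05} I. Putnam, \emph{Lifting factor maps to resolving maps}, Israel J. Math. 146 (2005), 253--280.

\bibitem[R73]{R73} M. Ratner, \emph{Markov partitions for Anosov flows on $n$-dimensional manifolds}, Israel J. Math. 15 (1973), 92--114.

\bibitem[Ro96]{Ro96} A. Rocha, \emph{Meromorphic extension of the Selberg zeta function for Kleinian groups via thermodynamic formalism}, Math. Proc. Cambridge Philos. Soc. 119 (1996), 179--190.

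\bibitem[S85]{S85} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics II}, Acta Math. 155 (1985), 243--260.

\bibitem[Z95]{Z95} A. Zeghib, \emph{Sur une notion d'autonomie de syst\`emes dynamiques, appliqu\'ee aux ensembles invariants des flots d'Anosov alg\'ebriques}, Ergodic Theory Dynam. Systems 15 (1995), 175--207.

\end{thebibliography}

\end{document}
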